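\documentclass[11pt, a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainth}{Theorem}
\renewcommand{\themainth}{\Alph{mainth}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{fact}[theorem]{Fact}

\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\rc}{\mathrm{c}}
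\newcommand{\rk}{\operatorname{rk}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\red}{\operatorname{red}}

\begin{document}
\title{On vanishing Lyapunov exponents and degenerating limits in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an endomorphism of $\bP^k$ over a non-archimedean field of residue characteristic $0$, we show that the Lyapunov exponents of the equilibrium measure are non-negative, and that the number of vanishing exponents equals the Abhyankar rank of almost every point of the Berkovich space. All the exponents vanish if and only if the support of the measure lies in a skeleton, and also if and only if the derivatives of the iterates are uniformly bounded. The case $k=1$ is due to Favre and Rivera-Letelier. As applications, we obtain a version of DeMarco--Faber's degenerating limit theorem on $\bP^k(\bC)$, and we characterize the meromorphic families of endomorphisms whose multipliers stay bounded.
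\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Throughout, $K$ denotes a complete and algebraically closed non-archimedean field, whose absolute value is non-trivial and whose residue field has characteristic $0$. The Berkovich projective space $\sP^k=\sP^k(K)$, $k\ge1$, is a compact space containing the set $\bP^k(K)$ of classical points and the Gauss point $\cS_G$. We write $z=(z_1,\ldots,z_k)$ for the affine coordinates, $H_\infty$ for the hyperplane at infinity, and $\sA^k:=\sP^k\setminus H_\infty$. For $\cS\in\sP^k$, let $\Omega_{\cS}$ be the completed algebraic closure of the residue field of $\cS$, and let $p_{\cS}\in\bP^k(\Omega_{\cS})$ be the tautological point. Conversely, a point $q$ of $\bP^k$ over a valued extension of $K$ defines a point $[q]\in\sP^k$.

\subsection{Ranks and skeleta}
The (Abhyankar) \emph{rank} of $\cS\in\sP^k$ is
\begin{gather*}
\rk(\cS):=\operatorname{tr.deg}\bigl(\widetilde{\Omega_{\cS}}/\widetilde K\bigr)+\dim_{\bQ}\bigl(|\Omega_{\cS}^*|/|K^*|\bigr)\in\{0,\ldots,k\},
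\end{gather*}
where the tilde denotes the residue field. When $k=1$, the points of types II and III have rank $1$, and those of types I and IV have rank $0$. A family $g_1,\ldots,g_s\in\Omega_{\cS}^*$ is \emph{monomial} if
\begin{gather*}
\Bigl|\sum_\alpha c_\alpha g^\alpha\Bigr|=\max_\alpha|c_\alpha g^\alpha|\quad\text{for every polynomial }\sum_\alpha c_\alpha T^\alpha\in K[T_1,\ldots,T_s].
\end{gather*}
The rank is the largest length of a monomial family. For $g=(g_1,\ldots,g_k)\in K[z]^k$, set
\begin{gather*}
\Sigma(g):=\bigl\{\cS\in\sA^k:g_1(p_{\cS}),\ldots,g_k(p_{\cS})\text{ is a monomial family}\bigr\}.
\end{gather*}
This is the preimage under $g$ of the standard skeleton $\bR^k$ of the $k$-dimensional torus. By a theorem of Ducros \cite{Ducros12}, it is a piecewise linear space on which $\log|h|$ is piecewise affine for every $h\in K(z)^*$. So each compact subset of $\Sigma(g)$ lies in a finite polyhedral complex. (The proofs below do not use this.)

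\subsection{The equilibrium measure and its Lyapunov exponents}
From now on, $f$ is an endomorphism of $\bP^k$ over $K$ of algebraic degree $d>1$. For a function $\phi$ on $\sP^k$, set
\begin{gather*}
(\Lambda\phi)(\cS):=d^{-k}\sum_{f(q)=p_{\cS}}\phi([q]),
\end{gather*}
where the points $q\in\bP^k(\Omega_{\cS})$ are counted with multiplicity. The equilibrium measure $\nu_f$ of Chambert-Loir \cite{CL06} is the Radon probability measure on $\sP^k$ such that
\begin{gather}
\int\phi\,d\nu_f=\lim_{n\to\infty}(\Lambda^n\phi)(\cS_G)\quad\text{for every }\phi\in C^0(\sP^k).\label{eq:defmeasure}
\end{gather}
It is $f$-invariant and mixing (see Subsection \ref{sec:green}), and we set $\sJ(f):=\supp\nu_f$. Its Lyapunov exponents $\chi_1\ge\cdots\ge\chi_k$ are the real numbers defined, through Kingman's theorem, by
\begin{gather*}
\chi_1+\cdots+\chi_j=\lim_{n\to\infty}\frac1n\log\bigl|\textstyle\bigwedge^jDf^n(p_{\cS})\bigr|\quad\text{for $\nu_f$-almost every }\cS.
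\end{gather*}
The operator norms are those of the spherical metric. We set $L(f):=\chi_1+\cdots+\chi_k$.

For $k=1$, Favre and Rivera-Letelier \cite[Th\'eor\`eme C, Corollaire D]{FRL25} proved the following dichotomy (see also Luo \cite{Luo22}). Either $L(f)>0$ and $\nu_f$ is carried by the classical points, or $L(f)=0$ and $\sJ(f)$ lies in a compact segment. In the latter case, $f$ has potential good reduction or is affine Bernoulli. Their proof rests on the tree structure of $\sP^1$.

For $k>1$, Favre \cite{Favre20} deduced $L(f)\ge0$ from complex dynamics when $f$ comes from a meromorphic family, and Gubler \cite{Gubler10} described the canonical measures of abelian varieties by skeleta. As far as we know, there has been no general result on the signs of the individual exponents, or on the nature of the points that carry $\nu_f$.

\subsection{Main results: the vanishing exponents and the rank of typical points}
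Our first theorem says that these two questions have the same answer.

\begin{mainth}\label{th:rank}
There is an integer $r=r(f)\in\{0,\ldots,k\}$ such that
\begin{gather*}
\chi_1\ge\cdots\ge\chi_{k-r}>0=\chi_{k-r+1}=\cdots=\chi_k
\end{gather*}
and such that every $\cS$ outside a $\nu_f$-null set has rank $r$. For these $\cS$, the field $\Omega_{\cS}$ is the completed algebraic closure of $K(g_1,\ldots,g_r)$ for some monomial family $g_1,\ldots,g_r$.

In particular, $\chi_k>0$ if and only if $\nu_f(\bP^k(K))=1$. This is the case as soon as $\sJ(f)$ contains one classical repelling periodic point.
\end{mainth}

Here repelling means that every multiplier has absolute value $>1$. The inequality $\chi_k\ge0$ is a non-archimedean counterpart of the theorem of Briend--Duval \cite{BD99}. Every value of $r$ occurs (see Section \ref{sec:example}).

In the extreme case $r=k$, the almost everywhere statement becomes a global one. This is the extension to all dimensions of the rigidity of Favre and Rivera-Letelier, and it may be compared with the characterization of complex Latt\`es maps by minimal exponents \cite{BertelootDupont05}.

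\begin{mainth}\label{th:rigid}
The following statements are equivalent.
\begin{itemize}
\item[(i)] $L(f)=0$.
\item[(ii)] The set of points of rank $k$ is not $\nu_f$-null.
\item[(iii)] There is $g\in K[z]^k$ such that the compact set $\sJ(f)$ is contained in $\Sigma(g)$.
\item[(iv)] $\sup_{n\ge1}\sup_{\cS\in\sP^k}|Df^n(p_{\cS})|<\infty$.
\end{itemize}
The set of all $f$ of degree $d$ having these properties is open for the topology defined by the absolute value of $K$.
\end{mainth}

So $\nu_f$ either charges no skeleton $\Sigma(g)$, or is supported on a single finite polyhedral complex. We do not claim that the dynamics on $\sJ(f)$ has a Bernoulli description as in dimension one.

The tree is replaced in our proofs by the space of bounded derivations of $\Omega_{\cS}$. This space is dual to Temkin's K\"ahler seminorm \cite{Temkin16}, and it turns out to be the neutral subspace of $Df$. The main step is a Schwarz lemma (Proposition \ref{th:schwarz}): a disk tangent to a bounded derivation $\xi$, and of radius $>1/\|\xi\|$, has a definite intersection with the postcritical set. Its proof uses the counting of inverse branches that goes back to Lyubich \cite{Lyubich83} and Briend--Duval \cite{BD01}, and that is used on $\sP^1$ in \cite{FRL25}. The Schwarz lemma rules out the directions of type IV, and it produces the polynomials $g_i$ in (iii) one after another.

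\subsection{Application: degenerating families on $\bP^k(\bC)$}
Let $\bD$ be the unit disk in $\bC$, and let $\bL$ be the completed field of complex Puiseux series, normalized by $|t|=e^{-1}$. A \emph{meromorphic family} of degree $d>1$ is given by $k+1$ forms of degree $d$ with coefficients in $\cO(\bD)[t^{-1}]$, which define an endomorphism $f_t$ of $\bP^k(\bC)$ for each $t\in\bD^*$. The same forms define an endomorphism $f$ over $\bL$. The family is \emph{degenerate} if $f$ does not have good reduction in the given coordinates. Let $\mu_{f_t}$ be the maximal entropy measure of $f_t$, let $L(f_t)$ be the sum of its Lyapunov exponents, and let $\red$ be the reduction map from $\sP^k(\bL)$ to the scheme $\bP^k_{\bC}$.

For $k=1$, DeMarco and Faber \cite{DF14} showed that in a degenerate family, $\mu_{f_t}$ tends to the purely atomic measure $\red_*\nu_f$. A computation in their proof was rectified by Okuyama \cite{Okuyama20}; for later developments in dimension one, see \cite{FG24,KN24,Okuyama26}. For every $k$, Favre \cite{Favre20} proved that $\mu_{f_t}$ tends to $\nu_f$ in the hybrid space, and he announced there that this would yield a generalization of \cite{DF14}. Combining his theorem with Theorem \ref{th:rank}, we find that the size of the limits on $\bP^k(\bC)$ is controlled by the number of vanishing exponents.

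\begin{mainth}\label{th:limit}
For every degenerate meromorphic family $f$, there is a countable union of subvarieties of $\bP^k(\bC)$ of dimension at most $\min\{r(f),k-1\}$ that carries every weak limit point of $(\mu_{f_t})$ as $t\to0$.

If $k=1$ or $\chi_k>0$, in particular if $\sJ(f)$ contains a classical repelling periodic point, then $\red_*\nu_f$ is a purely atomic measure on $\bP^k(\bC)$ and
\begin{gather*}
\lim_{t\to0}\mu_{f_t}=\red_*\nu_f\quad\text{weakly on }\bP^k(\bC).
\end{gather*}
\end{mainth}

The bound on the dimension is sharp. We make no assertion on convergence when $k>1$ and $r(f)>0$.

Let $\rho_n(t)$ be the largest modulus of an eigenvalue of $Df_t^n$ at a fixed point of $f_t^n$. For $k=1$, the next theorem is \cite[Th\'eor\`eme 4.4]{FRL25} (see also \cite{Favre25}). The equivalence of (a) and (b) was already observed in \cite{Favre20} for every $k$.

\begin{mainth}\label{th:multiplier}
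For every meromorphic family $f$, the following statements are equivalent.
\begin{itemize}
\item[(a)] $L(f)=0$, that is, $\sJ(f)$ is contained in a skeleton $\Sigma(g)$.
\item[(b)] $L(f_t)$ is bounded near $t=0$.
\item[(c)] For each $n$, $\rho_n(t)$ is bounded near $t=0$.
\item[(d)] There is $C$ such that $\rho_n(t)\le C^n$ for all $n$ and all $0<|t|\le1/2$.
\end{itemize}
\end{mainth}

\subsection*{Organization of the paper}
Section \ref{sec:background} collects the background. In Section \ref{sec:regular}, we approximate the K\"ahler norm and define the regular points, and in Section \ref{sec:branch} we prove the Schwarz lemma. Theorems \ref{th:rank} and \ref{th:rigid} are proved in Sections \ref{sec:proofA} and \ref{sec:proofB}, and Theorems \ref{th:limit} and \ref{th:multiplier} in Section \ref{sec:proofCD}. Examples are given in Section \ref{sec:example}.

\section{Background from Berkovich dynamics}\label{sec:background}

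The letter $\Omega$ denotes a complete and algebraically closed valued extension of $K$. Every non-zero integer has absolute value $1$ in $\Omega$. For a subfield $E\subset\Omega$, let $E^{\rc}$ be the closure in $\Omega$ of the algebraic closure of $E$; it is again complete and algebraically closed. We write $|\cdot|_\infty$ for the maximum norm. Hypersurfaces and divisors are defined over $K$ unless otherwise stated.

\subsection{Valued fields and bounded derivations}

\begin{fact}\label{th:monomial}
(1) Lifting a transcendence basis of $\widetilde{\Omega_{\cS}}/\widetilde K$ and a basis of $|\Omega_{\cS}^*|/|K^*|$, we get a monomial family $g_1,\ldots,g_s$ with $s=\rk(\cS)$. The extension $\Omega_{\cS}/K'$, where $K':=K(g_1,\ldots,g_s)^{\rc}$, is immediate: for each $a\in\Omega_{\cS}^*$ there is $c\in K'$ with $|a-c|<|a|$.

(2) Let $g_1,\ldots,g_s$ be a monomial family, and let $a\ne0$ satisfy $|a-c|\ge|a|$ for every $c\in K(g_1,\ldots,g_s)^{\rc}$. Then $g_1,\ldots,g_s,a$ is a monomial family. Indeed, $|a-c|=\max\{|a|,|c|\}$ for these $c$, and a polynomial in $a$ splits into linear factors.
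\end{fact}

\begin{fact}[Berkovich {\cite[Theorem 6.3.2]{Berkovich93}}]\label{th:etale}
Since the residue characteristic is $0$, every finite \'etale covering of a closed disk over $\Omega$ is a disjoint union of copies of this disk.
\end{fact}

Let $K\subset E\subset\Omega$. A $K$-derivation $\xi:E\to\Omega$ is \emph{bounded} if $\|\xi\|:=\sup_{a\in E^*}|\xi a|/|a|$ is finite. The next lemma is standard (cf.\ \cite{Temkin16}).

\begin{lemma}\label{th:extension}
A bounded $K$-derivation $E\to\Omega$ has a unique bounded extension to $E^{\rc}$, and this extension has the same norm.
\end{lemma}

\begin{proof}
The derivation $\xi$ extends to completions by continuity, and it extends uniquely to algebraic extensions. It remains to check that the norm is preserved in a finite extension of a complete field. Such an extension is tame, so it is a tower of extensions $E(\alpha)/E$, of degree $m$ say, in which $1,\alpha,\ldots,\alpha^{m-1}$ is an orthogonal basis and one of the following holds (see \cite[Chapter II, \S7]{Neukirch}). Either $\alpha^m\in E$; or $|\alpha|=1$ and the minimal polynomial $M$ of $\alpha$ has coefficients of absolute value $\le1$ and satisfies $|M'(\alpha)|=1$. Differentiating the equation of $\alpha$ gives $|\xi\alpha|\le\|\xi\||\alpha|$ in both cases. Hence $|\xi(\sum a_i\alpha^i)|\le\|\xi\|\max_i|a_i\alpha^i|=\|\xi\||\sum a_i\alpha^i|$.
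\end{proof}

If $g_1,\ldots,g_s$ is a monomial family and $\Omega=K(g_1,\ldots,g_s)^{\rc}$, then by this lemma the bounded $K$-derivations of $\Omega$ have the basis $(g_i\partial/\partial g_i)_{i\le s}$, and
\begin{gather}
\|\xi\|=\max_i|\xi g_i|/|g_i|.\label{eq:monomialnorm}
\end{gather}

\subsection{The K\"ahler norm}
Let $p\in\bP^k(\Omega)$, and let $T_p\cong\Omega^k$ be the algebraic tangent space at $p$. The spherical norm $|v|$ on $T_p$ is the maximum norm in any standard chart in which the coordinates of $p$ have absolute value $\le1$. In the chart $z$,
\begin{gather}
\frac{|v|_\infty}{\max\{1,|p|_\infty\}^2}\le|v|\le\frac{|v|_\infty}{\max\{1,|p|_\infty\}}.\label{eq:spherical}
\end{gather}
The \emph{K\"ahler norm} of $v\in T_p$ is
\begin{gather*}
\|v\|:=\sup\Bigl\{\frac{|dh(v)|}{|h(p)|}:h\in K(z)\text{ is regular at }p\Bigr\}\in[0,\infty],
\end{gather*}
where $0/0:=0$. It suffices to let $h$ run over the polynomials of a standard chart containing $p$, and we have $|v|\le\|v\|$. Set
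\begin{gather*}
C_p:=\{v\in T_p:\|v\|<\infty\}.
\end{gather*}

Suppose that $\Omega=K(p)^{\rc}$, as is the case for $p=p_{\cS}$. A vector $v\in C_p$ kills the functions vanishing at $p$, so it is the same thing as a bounded $K$-derivation $K(p)\to\Omega$. By Lemma \ref{th:extension}, $\xi\mapsto\xi p$ is therefore an isometric isomorphism from the space of bounded $K$-derivations of $\Omega$ onto $C_p$. Since $f$ is finite, we also have $\Omega=K(f(p))^{\rc}$, and $Df(\xi p)=\xi(f(p))$. Hence
\begin{gather}
Df:(C_p,\|\cdot\|)\to(C_{f(p)},\|\cdot\|)\quad\text{is a bijective isometry.}\label{eq:isometry}
\end{gather}
We call $\cS$ \emph{full} if $C_p=T_p$ for $p=p_{\cS}$. The Gauss point is full. By \eqref{eq:isometry}, $\cS$ is full if and only if $f(\cS)$ is.

\subsection{The Green function and the equilibrium measure}\label{sec:green}
We claim no novelty for this subsection. The integrability below is due to Chambert-Loir--Thuillier \cite{CLT09}. For mixing, see \cite{FRL10} when $k=1$; in higher dimension it has also been studied by Gauthier and Vigny. We include the proofs because the same estimates are needed later.

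Let $F=(F_0,\ldots,F_k)$ be a homogeneous lift of $f$, and set $G:=\lim_nd^{-n}\log|F^n|_\infty$. Then $G\circ F=dG$, and $|G-\log|\cdot|_\infty|\le\log c_0$ for some constant $c_0$. For a form $h\in K[X_0,\ldots,X_k]$, the function $|h|_G:=|h|e^{-(\deg h)G}$ is continuous on $\sP^k$.

Suppose that $\|v\|\le c|v|$ on $T_{p_{\cS}}$. In a chart in which the coordinates of $p_{\cS}$ have absolute value $\le1$, this bounds the partial derivatives of polynomials. With Euler's identity we obtain, for $c':=c_0c$,
\begin{gather}
|\partial h/\partial X_j|_G(\cS)\le c'\,|h|_G(\cS)\quad\text{for every form }h\text{ and every }j.\label{eq:bernstein}
\end{gather}
Iterating \eqref{eq:bernstein} $\deg h$ times bounds the coefficients of $h$. So \eqref{eq:bernstein} implies
\begin{gather}
\sup_{\sP^k}|h|_G\le(c_0c')^{\deg h}|h|_G(\cS)\quad\text{for every form }h.\label{eq:izumi}
\end{gather}
In particular, a full point lies on no hypersurface.

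For a rational number $\kappa>0$, let $\cQ(\kappa)$ be the set of functions $\max_i(\kappa/\deg h_i)\log|h_i|_G$, where the $h_i$ are finitely many non-zero forms of positive degree. The differences of two finite-valued members of the same $\cQ(\kappa)$ are dense in $C^0(\sP^k)$, by the Stone--Weierstrass theorem for lattices.

The lift $F$ identifies $\cO(dm)$ with $f^*\cO(m)$. A form $h$ of degree $dm$ thus has a norm $\Nm(h)$ under the finite flat map $f$. It is a form of degree $d^km$, and $|\Nm(h)|_G(p)=\prod_{f(q)=p}|h|_G(q)$. Given a member of $\cQ(\kappa)$, we may assume that all the $h_i$ have the same degree $dm$. Applying Gauss's lemma to the polynomial $\Nm(\sum\lambda_ih_i)$ in the variables $\lambda_i$, we get
\begin{gather}
\Lambda\cQ(\kappa)\subset\cQ(\kappa/d).\label{eq:contract}
\end{gather}
Hence $\Lambda$ preserves $C^0(\sP^k)$, and by \eqref{eq:defmeasure},
\begin{gather}
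\int\Lambda\phi\,d\nu_f=\int\phi\,d\nu_f.\label{eq:balanced}
\end{gather}
As $\nu_f$ is a Radon measure, \eqref{eq:balanced} extends to the indicator functions of open sets, and then to all bounded Borel functions. It implies that $\nu_f$ is $f$-invariant and that $f^{-1}(\sJ(f))=\sJ(f)$.

\begin{lemma}\label{th:basic}
$(1)$ For every non-zero form $h$, the function $\log|h|_G$ is $\nu_f$-integrable. In particular, $\nu_f$ charges no hypersurface, and $\log|\det Df|$ is integrable.

$(2)$ The measure $\nu_f$ is mixing.

$(3)$ If $\sJ(f)$ contains a full point, then $\sup_{\sP^k}|h|_G=\sup_{\sJ(f)}|h|_G$ for every form $h$.
\end{lemma}

\begin{proof}
The finitely many preimages of $\cS_G$ are full. By \eqref{eq:izumi}, there is $c$ such that $(\Lambda\phi)(\cS_G)\ge\sup\phi-c\kappa$ for all $\kappa$ and all $\phi\in\cQ(\kappa)$. With \eqref{eq:contract}, induction gives $(\Lambda^n\phi)(\cS_G)\ge\sup\phi-2c\kappa$. Since $\phi$ is upper semicontinuous,
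\begin{gather*}
\int\phi\,d\nu_f\ge\sup\phi-2c\kappa,
\end{gather*}
which proves (1). Applied to $\Lambda^n\phi\in\cQ(\kappa/d^n)$, this inequality shows that $\Lambda^n\phi\to\int\phi\,d\nu_f$ in $L^1(\nu_f)$. By density, the same holds for every $\phi\in L^1(\nu_f)$. As $\int(\psi\circ f^n)\phi\,d\nu_f=\int\psi\,\Lambda^n\phi\,d\nu_f$ for bounded $\psi$, we obtain (2).

For (3), let $\kappa:=\deg h>0$. The characteristic polynomial of the section $h^{d^n}$ of $(f^n)^*\cO(\kappa)$ has as its $i$-th coefficient a form $a_i$ of degree $i\kappa$. Thus the function
\begin{gather*}
\phi_n(\cS):=\max_{f^n(q)=p_{\cS}}\log|h|_G(q)=d^{-n}\max_i\tfrac1i\log|a_i|_G(\cS)
\end{gather*}
belongs to $\cQ(\kappa/d^n)$. At a full point $\cS\in\sJ(f)$, \eqref{eq:izumi} gives
\begin{gather*}
\sup_{\sP^k}\log|h|_G=\sup_{\sP^k}\phi_n\le\phi_n(\cS)+O(d^{-n})\le\sup_{\sJ(f)}\log|h|_G+O(d^{-n}),
\end{gather*}
and we let $n\to\infty$.
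\end{proof}

\subsection{Totally invariant sets}
We need the following classical observation.

\begin{lemma}\label{th:invariant}
Let $E\subset\sP^k$ be contained in a hypersurface and satisfy $f^{-1}(E)=E$. Then $\det Df^m$ vanishes on $E$ for some $m\ge1$.
\end{lemma}

\begin{proof}
Let $W$ be the Zariski closure of $E$. Since $f$ is finite, flat and surjective, it is closed and open, and $f(W)=W=f^{-1}(W)$. So $f$ permutes the irreducible components of $W$, and some $f^m$ fixes each of them. Let $V$ be a component. The preimages under $f^m$ of a general point of $V$ all lie in $V$, so there are at most $d^{m\dim V}<d^{mk}$ of them, and one of them is critical. The critical locus of $f^m$ in $V$ therefore dominates $V$, and so equals $V$.
\end{proof}

\section{Regular points}\label{sec:regular}

Let $\cS\in\sA^k$ and $p=p_{\cS}$. For each finite set $\cH\subset K[z]\setminus\{0\}$ containing $z_1,\ldots,z_k$, set
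\begin{gather*}
N_{\cH}(v):=\max_{h\in\cH}\frac{|dh(v)|}{\max\{1,|h(p)|\}},\quad v\in T_p.
\end{gather*}
These norms increase with $\cH$, and $N_{\cH}(v)\ge|v|$ by \eqref{eq:spherical}. Multiplying polynomials by large constants, we see that $\sup_{\cH}N_{\cH}=\|\cdot\|$.

By the Smith normal form, there is a basis $(e_j)$ of $T_p$, orthonormal for $|\cdot|$, in which
\begin{gather*}
N_{\cH}\Bigl(\sum v_je_j\Bigr)=\max_j\tau_j^{\cH}|v_j|,\quad 1\le\tau_1^{\cH}\le\cdots\le\tau_k^{\cH}.
\end{gather*}
The number $\tau_j^{\cH}$ is the minimum, over the $j$-dimensional subspaces, of the maximum of $N_{\cH}(v)/|v|$ on the subspace. Hence it increases with $\cH$. It is a ratio of maxima of minors, and so is a continuous function on $\sA^k$. Set $\tau_j:=\sup_{\cH}\tau_j^{\cH}\in[1,\infty]$, with the conventions $\tau_0:=1$ and $\tau_{k+1}^{\cH}:=\infty$. Distances in $T_p$ refer to the spherical norm.

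\begin{lemma}\label{th:linear}
Let $r$ be the number of $j\in\{1,\ldots,k\}$ such that $\tau_j(\cS)<\infty$. Then $\dim C_p=r$, and for every $\cH$,
\begin{align}
\|v\|&\le\tau_r|v|&&\text{for }v\in C_p,\label{eq:lin0}\\
\dist(v,C_p)&\le(\tau_r/\tau_{r+1}^{\cH})\,N_{\cH}(v)&&\text{for }v\in T_p,\label{eq:lin1}\\
\|v\|&\le\Bigl(\prod_{j\le r}\tau_j/\tau_j^{\cH}\Bigr)N_{\cH}(v)&&\text{for }v\in C_p.\label{eq:lin2}
\end{align}
\end{lemma}

\begin{proof}
On $C_p$, the norm $\|\cdot\|$ is bounded by a multiple of $|\cdot|$, so $\dim C_p\le r$. Let $W_{\cH}$ be the span of $e_1,\ldots,e_r$. The Grassmannian of $r$-planes is complete for the metric $\delta(W,W'):=\max_{v\in W\setminus\{0\}}\dist(v,W')/|v|$. For $\cH'\supset\cH$ and $v\in W_{\cH'}$, we have $N_{\cH}(v)\le N_{\cH'}(v)\le\tau_r|v|$, so that
\begin{gather*}
\delta(W_{\cH'},W_{\cH})\le\tau_r/\tau_{r+1}^{\cH}.
\end{gather*}
The right hand side tends to $0$, so the net $(W_{\cH})$ converges to an $r$-plane $W$, on which $N_{\cH}\le\tau_r|\cdot|$ for all $\cH$. Thus $W=C_p$, \eqref{eq:lin0} holds, and $\delta(W_{\cH},C_p)\le\tau_r/\tau_{r+1}^{\cH}$.

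Each $v\in T_p$ is a sum $v'+v''$ with $v'\in W_{\cH}$, $|v'|\le N_{\cH}(v)$ and $|v''|\le N_{\cH}(v)/\tau_{r+1}^{\cH}$. This gives \eqref{eq:lin1}.

For an $r$-plane $W$, let $\Delta_{\cH}(W)$ be the product of the singular values of $N_{\cH}|_W$ relative to $|\cdot|$. It is continuous in $W$ and increases with $\cH$. By the min-max characterization, $\Delta_{\cH}(C_p)\ge\prod_{j\le r}\tau_j^{\cH}$. For every $\cH'$, we also have
\begin{gather*}
\Delta_{\cH'}(C_p)=\lim_{\cH''}\Delta_{\cH'}(W_{\cH''})\le\sup_{\cH''}\Delta_{\cH''}(W_{\cH''})\le\prod_{j\le r}\tau_j.
\end{gather*}
If $\cH'\supset\cH$, then the singular values of $N_{\cH'}$ relative to $N_{\cH}$ on $C_p$ are all $\ge1$, and their product is $\Delta_{\cH'}(C_p)/\Delta_{\cH}(C_p)$. This product therefore bounds $N_{\cH'}/N_{\cH}$ on $C_p$, and \eqref{eq:lin2} follows.
\end{proof}

The functions $\tau_j$ are lower semicontinuous, so $\dim C_{p_{\cS}}$ is a Borel function on $\sA^k$. It is $f$-invariant by \eqref{eq:isometry}, and hence almost everywhere constant. \emph{From now on, $r$ denotes this constant.}

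Since $\nu_f$ is a Radon measure, $\int\arctan\tau_j\,d\nu_f=\sup_{\cH}\int\arctan\tau_j^{\cH}\,d\nu_f$. We can thus fix a sequence $\cH_1\subset\cH_2\subset\cdots$ such that $\tau_j^{\cH_m}\to\tau_j$ almost everywhere for every $j$. Write $N_m:=N_{\cH_m}$. For $\epsilon>0$, the Borel sets
\begin{gather*}
E_{m,\epsilon}:=\Bigl\{\cS\in\sA^k:\dim C_{p_{\cS}}=r,\ \ \tau_r/\tau_{r+1}^{\cH_m}\le\epsilon,\ \ \prod_{j\le r}\tau_j/\tau_j^{\cH_m}\le1+\epsilon\Bigr\}
\end{gather*}
then satisfy $\lim_m\nu_f(E_{m,\epsilon})=1$.

Let $Y$ be the hypersurface of critical values of $f$, and let $H_m$ be the union of $H_\infty$ and the zero sets of the members of $\cH_m$. The set
\begin{gather*}
\cZ:=\bigcup_{n\ge0}\bigcup_{m\ge1}f^n(Y\cup H_m)
\end{gather*}
is a countable union of hypersurfaces, so $\nu_f(\cZ)=0$. A point $p\notin\cZ$ has $d^{kn}$ distinct preimages under $f^n$, none of which is in $\cZ$, and $f^n$ is \'etale at each of them.

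\begin{definition}[regular points]
A point $\cS\in\sP^k\setminus\cZ$ is \emph{regular} if $\dim C_{p_{\cS}}=r$ and, for every $\epsilon>0$,
\begin{gather*}
\inf_m\liminf_{n\to\infty}\bigl(\Lambda^n1_{\sP^k\setminus E_{m,\epsilon}}\bigr)(\cS)=0.
\end{gather*}
\end{definition}

It is enough to consider rational $\epsilon$. By Fatou's lemma and \eqref{eq:balanced}, $\nu_f$-almost every point is regular.

\section{Inverse branches and a Schwarz lemma}\label{sec:branch}

For $R\in|\Omega^*|$, let $D(R)$ be the closed disk $\{|T|\le R\}$ over $\Omega$. For an analytic map $\gamma:D(R)\to\bP^k_\Omega$ and an effective divisor $H$ not containing $\gamma(0)$, let $\gamma\cdot H$ be the degree of $\gamma^*H$. Recall that the divisor $f^n_*H$ has support $f^n(H)$ and degree $d^{(k-1)n}\deg H$.

\begin{definition}[admissible disks]
The disk $\gamma$ is \emph{admissible, of degree $\le c$}, if $\gamma(0)\notin\cZ$ and $\gamma\cdot H\le c\deg H$ for every effective divisor $H$ not containing $\gamma(0)$. Its \emph{postcritical weight} is
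\begin{gather*}
w(\gamma):=\sum_{n\ge0}d^{-kn}\,\gamma\cdot f^n_*Y.
\end{gather*}
\end{definition}

The $n$-th term of this series is at most $c(\deg Y)d^{-n}$. A polynomial map of degree $\le c$ with $\gamma(0)\notin\cZ$ is admissible of degree $\le c$.

A \emph{lift of order $n$} of $\gamma$ is an analytic map $\gamma_n:D(R)\to\bP^k_\Omega$ such that $f^n\circ\gamma_n=\gamma$. It is determined by its center $\gamma_n(0)$. On the set of backward orbits $(q_n)_{n\ge0}$ of a point $q_0\notin\cZ$, we use the uniform probability, in which $q_{n+1}$ is chosen uniformly among the $d^k$ preimages of $q_n$.

\begin{lemma}\label{th:lifts}
Let $\gamma$ be admissible. With probability $\ge1-w(\gamma)$, a backward orbit $(q_n)$ of $\gamma(0)$ has the following property: each $q_n$ is the center of a lift $\gamma_n$ of order $n$, and for every $m$, the image of $\gamma_n$ misses $H_m$ for $n\gg1$.
\end{lemma}

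\begin{proof}
Let $H$ be $Y$ or some $H_m$. We claim that at most $\gamma\cdot f^n_*H$ lifts of order $n$ meet $H$. Fix $T_0\in D(R)$, and let $h$ be a local equation of $H$ near the finite set $f^{-n}(\gamma(T_0))$. The norm of $h$ under $f^n$ is a local equation of $f^n_*H$. Its pullback by $\gamma$ is the product of the values of $h$ at the $d^{kn}$ preimages of $\gamma$ over an algebraic closure of $\Omega((T-T_0))$. All these values are integral over $\Omega[[T-T_0]]$, and distinct lifts are distinct preimages. Hence $\gamma^*f^n_*H\ge\sum_{\gamma_n}\gamma_n^*H$, which proves the claim.

By Fact \ref{th:etale}, a lift of order $n$ that misses $Y$ has $d^k$ lifts under $f$. The number $\ell_n$ of lifts of order $n$ thus satisfies $\ell_{n+1}\ge d^k(\ell_n-\gamma\cdot f^n_*Y)$, so $d^{-kn}\ell_n\ge1-w(\gamma)$. The events that $q_n$ is the center of a lift decrease with $n$, so they all hold with probability $\ge1-w(\gamma)$. Finally, the probability that $q_n$ is the center of a lift meeting $H_m$ is $O(d^{-n})$ by the claim, and the Borel--Cantelli lemma applies.
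\end{proof}

\begin{lemma}\label{th:balls}
Let $p\in\bP^k(\Omega)\setminus\cZ$ and $\delta>0$. There is $\rho\in|K^*|$ such that, with probability $\ge1-\delta$, a backward orbit $(q_n)$ of $p$ has the following property. For every $m$ and for $n\gg1$, the local inverse $\psi$ of $f^n$ sending $p$ to $q_n$ converges on the ball $\{p+u:|u|_\infty\le\rho\}$, and for every $h\in\cH_m$,
\begin{gather}
\frac{h(\psi(p+u))}{h(q_n)}=1+\sum_{|\alpha|\ge1}c_\alpha u^\alpha,\quad|c_\alpha|\rho^{|\alpha|}<1.\label{eq:unit}
\end{gather}
\end{lemma}

\begin{proof}
In an extension of $\Omega$, choose $\zeta=(\zeta_1,\ldots,\zeta_k)$ with $|\zeta_i|=1$ and with residues algebraically independent over $\widetilde\Omega$. Consider $\gamma(T):=p+T\zeta$ on $D(\rho)$. Each term of $w(\gamma)$ vanishes for small $\rho$, so $w(\gamma)\le\delta$ for some $\rho$, by dominated convergence. Apply Lemma \ref{th:lifts} to $\gamma$.

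The Taylor series of $\gamma_n$ is $\psi(p+T\zeta)$. Define the coefficients $c_\alpha\in\Omega$ by the formal expansion in \eqref{eq:unit}. The coefficient of $T^j$ in $(h\circ\gamma_n)/h(q_n)$ then has absolute value $\max_{|\alpha|=j}|c_\alpha|$. If $\gamma_n$ misses $H_m$, then $h\circ\gamma_n$ is analytic and has no zero on $D(\rho)$. Hence $|c_\alpha|\rho^{|\alpha|}$ is $<1$ and tends to $0$. Taking $h=z_1,\ldots,z_k$ shows that $\psi$ converges on the ball.
\end{proof}

The following is the key result. We allow the $1$-jet of the disk to be only close to $(p,v)$, because a bounded derivation need not be tangent to a convenient algebraic curve.

\begin{proposition}[a Schwarz lemma]\label{th:schwarz}
Let $\cS$ be regular, $p=p_{\cS}$, and $v\in C_p\setminus\{0\}$. There is $\eta>0$ such that every admissible disk $\gamma:D(R)\to\bP^k_{\Omega_{\cS}}$ with
\begin{gather*}
w(\gamma)\le1/2,\quad|\gamma(0)-p|_\infty\le\eta,\quad|\gamma'(0)-v|_\infty\le\eta
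\end{gather*}
satisfies $R\le1/\|v\|$.
\end{proposition}

\begin{proof}
Let $\rho$ be given by Lemma \ref{th:balls} for $\delta=1/8$. Choose $\eta\in(0,\rho)$ such that
\begin{gather*}
\eta':=\max\{\eta/\rho,\ \eta|v|_\infty/\rho^2\}<\|v\|.
\end{gather*}
Let $\gamma$ be as in the statement, and set $p':=\gamma(0)$ and $v':=\gamma'(0)$. Fix $\epsilon>0$. Since $\cS$ is regular, there is $m$ such that, for infinitely many $n$, fewer than $1/8$ of the points $q\in f^{-n}(p)$ satisfy $[q]\notin E_{m,\epsilon}$. For large such $n$, Lemmas \ref{th:balls} and \ref{th:lifts} give the following.
\begin{itemize}
\item More than $2/3$ of the points $q\in f^{-n}(p)$ satisfy $[q]\in E_{m,\epsilon}$ and have an inverse branch $\psi_q$ on the ball that satisfies \eqref{eq:unit} for all $h\in\cH_m$.
\item More than $1/3$ of the points of $f^{-n}(p')$ are centers of lifts of $\gamma$ that miss $H_m$.
\end{itemize}
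The points $\psi_q(p')$ are distinct, by the identity principle and because $f^n$ is \'etale over $p'$. So there are a branch $\psi=\psi_q$ as in the first item and a lift $\gamma_n$ as in the second one such that $\gamma_n(0)=\psi(p')$. Near $T=0$, we have $\gamma_n=\psi\circ\gamma$.

Let $h\in\cH_m$ and $\phi:=(h\circ\psi)/h(q)$. By \eqref{eq:unit}, we have $|\phi(p')|=1$ and $|d\phi_{p'}(v')-d\phi_p(v)|\le\eta'$. Since $h\circ\gamma_n$ has no zero on $D(R)$, we also have $|d\phi_{p'}(v')|\le1/R$. Hence
\begin{gather*}
N_m(D\psi_p(v))\le\max\{1/R,\eta'\}.
\end{gather*}
By \eqref{eq:isometry}, the vector $D\psi_p(v)$ lies in $C_q$ and has K\"ahler norm $\|v\|$. As $[q]\in E_{m,\epsilon}$, \eqref{eq:lin2} yields $\|v\|\le(1+\epsilon)\max\{1/R,\eta'\}$. Letting $\epsilon\to0$ and using $\eta'<\|v\|$, we get $\|v\|\le1/R$.
\end{proof}

\section{Proof of Theorem \ref{th:rank}}\label{sec:proofA}

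Recall that $r$ is the almost sure value of $\dim C_{p_{\cS}}$.

\medskip
{\bfseries (a.1).} We first determine the signs of the exponents. Let $\hat\sP$ be the set of backward orbits $\hat\cS=(\cS_{-n})_{n\ge0}$ in $\sP^k$, with the $\sigma$-algebra generated by the coordinates. Let $\hat\nu$ be the law of the Markov chain with initial law $\nu_f$ and transition operator $\Lambda$. By \eqref{eq:balanced}, each coordinate has law $\nu_f$. So $\hat\nu$ is invariant under $\hat f(\cS_0,\cS_{-1},\ldots):=(f(\cS_0),\cS_0,\ldots)$. Given $\cS_0\notin\cZ$, the chain is the image of a uniform backward orbit $(q_n)$ of $p=p_{\cS_0}$.

Let $a_{m,n}(\hat\cS)$ be the operator norm of $(Df^n)^{-1}:(T_p,|\cdot|)\to(T_{q_n},N_m)$. It is a Borel function of $\cS_{-n}$. When \eqref{eq:unit} holds for all $h\in\cH_m$, we have $a_{m,n}\le\max\{1,|p|_\infty\}^2/\rho$ by \eqref{eq:spherical}. The radius $\rho$ in Lemma \ref{th:balls} does not depend on $m$, and $\delta$ is arbitrary. Hence
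\begin{gather*}
a:=\sup_m\limsup_{n\to\infty}a_{m,n}<\infty\quad\hat\nu\text{-almost everywhere}.
\end{gather*}
Choose $b$ with $\hat\nu(a<b)>3/4$, and set $\epsilon:=1/(2b)$. Then choose $m$ with $\nu_f(E_{m,\epsilon})>3/4$. For some $n_0\ge1$, the set
\begin{gather*}
\hat E:=\bigl\{\hat\cS:\cS_0\in E_{m,\epsilon}\setminus\cZ,\text{ and }a_{m,n}(\hat\cS)\le b\text{ for all }n\ge n_0\bigr\}
\end{gather*}
has positive measure. By Birkhoff's theorem, almost every $\hat\cS\in\hat E$ has return times $0=t_0<t_1<t_2<\cdots$ to $\hat E$ under $\hat f$ such that $t_{j+1}-t_j\ge n_0$ and $t_j=O(j)$.

\medskip
{\bfseries (a.2).} Let $\sigma_1(n)\ge\cdots\ge\sigma_k(n)$ be the singular values of $Df^n(p)$ for the spherical norms. Fix $\hat\cS$ as above such that also $n^{-1}\log\sigma_i(n)\to\chi_i$ for every $i$. Set $p_j:=f^{t_j}(p)$.

For $j\ge1$ and $v\in T_p$, we have $|v|\le N_m(v)\le b|Df^{t_j}v|$, because $\hat f^{t_j}(\hat\cS)\in\hat E$. Thus $\sigma_k(t_j)\ge1/b$, and $\chi_k\ge0$.

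For $v\in C_p$, \eqref{eq:isometry} and \eqref{eq:lin0} give $|Df^nv|\le\|Df^nv\|=\|v\|\le\tau_r(\cS_0)|v|$. If $r>0$, then $\sigma_{k-r+1}(n)$ is bounded, and $\chi_{k-r+1}\le0$.

Let $n:=t_{j+1}-t_j$ and $v\in T_{p_j}$. By \eqref{eq:lin1} and the definition of $\hat E$,
\begin{gather*}
\dist(v,C_{p_j})\le\epsilon N_m(v)\le\epsilon b\,|Df^nv|=\tfrac12|Df^nv|.
\end{gather*}
We may add to $v$ any element of $C_{p_j}$, and $Df^n(C_{p_j})=C_{p_{j+1}}$. Hence $\dist(Df^nv,C_{p_{j+1}})\ge2\dist(v,C_{p_j})$. On an orthogonal complement of $C_p$ in $T_p$, we therefore have $|Df^{t_j}v|\ge2^j|v|$. If $r<k$, then $\sigma_{k-r}(t_j)\ge2^j$, and $\chi_{k-r}>0$ since $t_j=O(j)$. This proves the assertion on the exponents.

\medskip
{\bfseries (b.1).} Let $\cS$ be regular, and set $\Omega:=\Omega_{\cS}$ and $p:=p_{\cS}$. Let $g_1,\ldots,g_s$ and $K'$ be as in Fact \ref{th:monomial}(1), so that $s=\rk(\cS)$. We claim that $\Omega=K'$. Granting this, the bounded derivations of $\Omega$ form a space of dimension $s$ (see \eqref{eq:monomialnorm}). Then $s=\dim C_p=r$, which is the assertion on the ranks and on $\Omega_{\cS}$.

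Suppose that $\Omega\ne K'$. Starting from $K'$, adjoin the coordinates of $p$ one at a time, taking $(\cdot)^{\rc}$ at each step, until $\Omega$ is reached. We obtain a complete and algebraically closed field $K''\supset K'$ and an element $y\notin K''$ such that $\Omega=K''(y)^{\rc}$. The distance $R_0:=\dist(y,K'')$ is positive. Since $\Omega/K''$ is immediate, it is not attained:
\begin{gather}
|y-c|>R_0\quad\text{for every }c\in K''.\label{eq:typeIV}
\end{gather}

The ring $K''[y]$ is dense in $\Omega$. Indeed, let $\alpha$ be algebraic over $K''(y)$, with minimal polynomial $M(y,U)$, where $M\in K''(T)[U]$. Let $\Theta\subset K''$ be the finite set of poles of the coefficients of $M$ and of zeros of its discriminant. By \eqref{eq:typeIV}, there is $c\in K''$ such that $|y-c|<|y-\theta|$ for all $\theta\in\Theta$. The closed disk $\{|T-c|\le|y-c|\}$ is defined over $K''$, contains $y$, and misses $\Theta$. By Fact \ref{th:etale}, $M$ splits into linear factors over the ring of $K''$-analytic functions on this disk. So $\alpha$ is the value at $y$ of such a function, and is a limit of elements of $K''[y]$.

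Factoring a polynomial $Q\in K''[T]$ and using \eqref{eq:typeIV}, we get $|Q'(y)|\le|Q(y)|/R_0$. Linear polynomials show that the constant $1/R_0$ is optimal. Hence $d/dy$ extends to a derivation $\xi$ of $\Omega$ with $\|\xi\|=1/R_0$. The vector $v:=\xi p\in C_p$ satisfies $\|v\|=1/R_0$.

\medskip
{\bfseries (b.2).} Let $\eta$ be given by Proposition \ref{th:schwarz} for this $v$. Choose $P\in K''[T]^k$ with
\begin{gather*}
|P(y)-p|_\infty<\eta\min\{1,R_0\}.
\end{gather*}
We may assume that $P(y)\notin\cZ$. For, by Baire's theorem, a ball in $K^k$ is not covered by the zero sets of countably many non-zero polynomials over $\Omega$, and we may add to $P$ a small constant in $K^k$. Note that
\begin{gather*}
|P'(y)-v|_\infty=|\xi(P(y)-p)|_\infty\le\eta.
\end{gather*}

For $R>R_0$ in $|\Omega^*|$, the disk $\gamma_R(T):=P(y+T)$ on $D(R)$ is admissible, of degree $\le\deg P$. Let $h_n\in K[z]$ be an affine equation of $f^n_*Y$. The polynomial $h_n\circ P$ is non-zero and has coefficients in $K''$, so its roots lie in $K''$. By \eqref{eq:typeIV}, $\gamma_R\cdot f^n_*Y=0$ when $R$ is close enough to $R_0$. By dominated convergence, $w(\gamma_R)\le1/2$ for some $R>R_0=1/\|v\|$. This contradicts Proposition \ref{th:schwarz}, and the claim holds.

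In particular, if $r=0$, then $\Omega_{\cS}=K$ for every regular $\cS$, that is, $\cS$ is classical. Conversely, classical points have rank $0$. So $\chi_k>0$ if and only if $\nu_f(\bP^k(K))=1$.

\medskip
{\bfseries (c).} Finally, suppose that $r>0$. We show that $\sJ(f)$ contains no classical repelling periodic point. Choose $n_1$ with $(\deg Y)\sum_{n>n_1}d^{-n}\le1/2$, and set $W:=H_\infty\cup\bigcup_{n\le n_1}f^n(Y)$.

Assume that some classical point $x\in\sJ(f)$ is not in $W$. For a small $\rho\in|K^*|$, the ball $\{|z-x|_\infty\le\rho\}$ misses $W$ over every extension of $K$. The open set $\{|z-x|_\infty<\rho\}$ of $\sP^k$ has positive measure, so it contains a regular point $\cS$. Let $p=p_{\cS}$, and take $v\in C_p$ with $|v|_\infty=1$. The disk $p+Tv$ on $D(\rho)$ has weight $\le1/2$, so $\|v\|\le1/\rho$ by Proposition \ref{th:schwarz}. But $\|v\|\ge\max_i|v_i|/|p_i-x_i|>1/\rho$, a contradiction.

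Hence the totally invariant set $\sJ(f)\cap\bP^k(K)$ lies in $W$. By Lemma \ref{th:invariant}, every periodic point in it has a zero multiplier. This completes the proof of Theorem \ref{th:rank}. \qed

\section{Proof of Theorem \ref{th:rigid}}\label{sec:proofB}

By Theorem \ref{th:rank}, each of (i) and (ii) is equivalent to $r=k$. The statement (iii) implies (ii), and (iv) implies $\chi_1\le0$, hence (i). So we suppose that $r=k$ and prove (iii), (iv) and the openness.

Every regular point $\cS$ is now full. It lies on no hypersurface, so evaluation at $p_{\cS}$ embeds $K(z)$ in $\Omega_{\cS}$. Moreover, every $K$-derivation of $K(z)$ extends to a bounded derivation of $\Omega_{\cS}$.

\medskip
{\bfseries (a.1).} We construct $g_1,\ldots,g_k\in K[z]$ inductively, so that they form a monomial family at every regular point. Suppose that $g_1,\ldots,g_s$ have been constructed, where $0\le s<k$. They are algebraically independent. Complete them by some of the $z_i$ to a transcendence basis $u=(u_1,\ldots,u_k)$ of $K(z)$, with $u_i=g_i$ for $i\le s$, and set $\xi:=\partial/\partial u_k$. Choose $b\in K[u]\setminus\{0\}$ such that
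\begin{gather*}
B:=K[u,1/b][z_1,\ldots,z_k]\subset K(z)
\end{gather*}
is finite, free and \'etale over $K[u,1/b]$.

For $h\in K[z]\setminus\{0\}$, the norm of $h$ from $B$ to $K[u,1/b]$ is the determinant of $h$ evaluated at the $k$ fixed matrices of multiplication by the $z_i$. It is thus the quotient of a non-zero polynomial $Q_h\in K[u]$ by a power of $b$, where $\deg Q_h\le c\deg h$ for a constant $c$ independent of $h$. By the Cayley--Hamilton theorem, $h$ divides $Q_h$ in $B$.

Choose $n_1$ with $c(\deg Y)\sum_{n>n_1}d^{-n}\le1/2$. Let $h_0\in K[z]$ be an affine equation of $\bigcup_{n\le n_1}f^n(Y)$, and set
\begin{gather*}
Q:=b\,Q_{h_0}\in K[u]\subset K[z].
\end{gather*}
We show that $g_{s+1}:=Q$ is suitable. Note that $Q$ does not depend on any point.

\medskip
{\bfseries (a.2).} Let $\cS$ be regular and $p=p_{\cS}$. Regard $K(z)$ as a subfield of $\Omega_{\cS}$, and let $\|\xi\|$ be the norm of $\xi$ there. We claim that the polynomial
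\begin{gather}
Q(u_1,\ldots,u_{k-1},u_k+T)=\sum_{j\ge0}\frac{\xi^jQ}{j!}T^j\in\Omega_{\cS}[T]\label{eq:taylor}
\end{gather}
has a zero with $|T|\le1/\|\xi\|$.

Otherwise, it has no zero on $D(R)$ for some $R>1/\|\xi\|$. The disk $T\mapsto(u_1,\ldots,u_k+T)$ on $D(R)$ then misses $\{b=0\}$. By Fact \ref{th:etale}, it lifts to a disk in $\operatorname{Spec}B$ centered at the point $B\subset\Omega_{\cS}$. Composing this lift with $z$, we get a disk $\gamma$ in affine space with $\gamma(0)=p$ and $\gamma'(0)=\xi p$.

For each $h\ne0$, the function $h\circ\gamma$ divides the non-zero polynomial $Q_h(u_1,\ldots,u_k+T)$. Hence $\gamma$ is admissible of degree $\le c$, and it misses $\{h_0=0\}$. So $w(\gamma)\le1/2$. Proposition \ref{th:schwarz} gives $R\le1/\|\xi p\|=1/\|\xi\|$, a contradiction.

By the claim and \eqref{eq:taylor},
\begin{gather*}
|Q|\le\max_{j\ge1}\frac{|\xi^jQ|}{\|\xi\|^j}\le\frac{|\xi Q|}{\|\xi\|}.
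\end{gather*}
The derivation $\xi$ kills $g_1,\ldots,g_s$, and therefore kills $K(g_1,\ldots,g_s)^{\rc}$. For every $a$ in this field,
\begin{gather*}
|Q-a|\ge|\xi(Q-a)|/\|\xi\|=|\xi Q|/\|\xi\|\ge|Q|.
\end{gather*}
By Fact \ref{th:monomial}(2), $g_1,\ldots,g_s,Q$ is a monomial family. This completes the induction.

\medskip
{\bfseries (b).} Set $g:=(g_1,\ldots,g_k)$ and $H:=H_\infty\cup\{g_1\cdots g_k=0\}$. The set $\Sigma(g)$ is closed in $\sP^k\setminus H$, and the regular points of $\sJ(f)$ are dense in $\sJ(f)$. Hence $\sJ_0:=\sJ(f)\setminus H$ is contained in $\Sigma(g)$, and it is dense in $\sJ(f)$. To prove (iii), we must show that $\sJ(f)$ misses $H$.

By \eqref{eq:monomialnorm}, each point of $\Sigma(g)$ is full, and its K\"ahler norm is $\|v\|=\max_i|dg_i(v)/g_i|$. No point of $H$ is full. So $\sJ_0$ is exactly the set of full points of $\sJ(f)$, and both $\sJ_0$ and $\sJ(f)\cap H$ are totally invariant. Using the spherical norm on $k$-forms, define a continuous function on $\sJ_0$ by
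\begin{gather*}
A:=\log\Bigl|\frac{dg_1}{g_1}\wedge\cdots\wedge\frac{dg_k}{g_k}\Bigr|.
\end{gather*}
The singular values of $\|\cdot\|$ relative to $|\cdot|$ are $\ge1$, and their product is $e^A$. Hence $\|v\|\le e^A|v|$. Taking determinants in \eqref{eq:isometry}, we get
\begin{gather}
A\circ f^n=A-\log|\det Df^n|\quad\text{on }\sJ_0.\label{eq:coboundary}
\end{gather}

By Lemma \ref{th:invariant}, $\det Df^m$ vanishes on $\sJ(f)\cap H$ for some $m$. The compact set $\{\cS\in\sJ(f):|\det Df^m|\ge e^{-1}\}$ thus lies in $\sJ_0$, and $A\le M$ on it for some $M$. By \eqref{eq:coboundary}, a point $\cS\in\sJ_0$ with $A(\cS)>M$ satisfies $A(f^m(\cS))>A(\cS)+1$. Then $A(f^{mj}(\cS))\to\infty$ as $j\to\infty$. By Poincar\'e recurrence, the set $\{A>M\}$ is $\nu_f$-null. It is open in $\sJ(f)$, so it is empty.

Consequently, \eqref{eq:bernstein} holds on $\sJ_0$ with the uniform constant $c':=c_0e^M$. By continuity, it holds on all of $\sJ(f)$. By \eqref{eq:izumi}, no point of $\sJ(f)$ lies on $H$. This proves (iii).

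\medskip
{\bfseries (c).} By Lemma \ref{th:basic}(3) and the uniform bound just obtained,
\begin{gather}
\sup_{\sP^k}|\partial h/\partial X_j|_G\le c'\sup_{\sP^k}|h|_G\quad\text{for every form }h\text{ and every }j.\label{eq:markov}
\end{gather}
Each component $h$ of $F^n$ satisfies $|h|_G\le c_0$, because $G\circ F^n=d^nG$. So the entries of $DF^n(X)$ are at most $c_0c'e^{(d^n-1)G(X)}$ in absolute value. At the point of $\bP^k$ defined by $X$,
\begin{gather*}
|Df^n|\le\frac{|DF^n(X)|_\infty\,|X|_\infty}{|F^n(X)|_\infty}\le c_0^3c'.
\end{gather*}
This proves (iv). Note that we have used only \eqref{eq:markov} here.

\medskip
{\bfseries (d).} It remains to prove the openness. For a component $h$ of $F^n$, Taylor's formula and \eqref{eq:markov} give
\begin{gather*}
|h(X+V)|\le c_0e^{d^nG(X)}\quad\text{whenever }c'|V|_\infty\le e^{G(X)}.
\end{gather*}
Letting $n\to\infty$, we get $G(X+V)\le G(X)$ for such $V$. Fix $0<\epsilon<1/(c_0c')$, so that $\epsilon<1$. Exchanging $X$ and $X+V$, we find that $G(X+V)=G(X)$ whenever $|V|_\infty\le\epsilon|X|_\infty$.

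If the coefficients of a lift $F'$ are close enough to those of $F$, then $|F'-F|_\infty\le\epsilon|F|_\infty$ over every extension of $K$. Then $G\circ F'=G\circ F=dG$, so $G$ is also the Green function of $F'$. By \eqref{eq:markov} and step {\bfseries (c)}, the endomorphism defined by $F'$ satisfies (iv). This completes the proof of Theorem \ref{th:rigid}. \qed

\section{Proofs of Theorems \ref{th:limit} and \ref{th:multiplier}}\label{sec:proofCD}

Let $f$ be a meromorphic family, and let $K=\bL$. We use the following two published results.

\begin{fact}[Favre {\cite[Theorems B and C]{Favre20}}]\label{th:hybrid}
As $t\to0$, $\mu_{f_t}$ converges weakly in the hybrid projective space to the equilibrium measure of $f$ over $\bC((t))$, which is the image of $\nu_f$. The fiber of the hybrid space over a small $t\ne0$ is $\bP^k(\bC)$, with the absolute value $|\cdot|^{1/\log|t|^{-1}}$. Moreover,
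\begin{gather*}
L(f_t)=L(f)\log|t|^{-1}+o(\log|t|^{-1}).
\end{gather*}
\end{fact}

\begin{fact}[Berteloot--Dupont--Molino {\cite[Theorem 1.5]{BDM08}}]\label{th:BDM}
For each $t\in\bD^*$, $L(f_t)$ is the limit of $d^{-kn}\sum_pn^{-1}\log|\det Df_t^n(p)|$, where $p$ runs over the repelling fixed points of $f_t^n$ in $\supp\mu_{f_t}$.
\end{fact}

\begin{proof}[Proof of Theorem {\rm\ref{th:limit}}]
{\bfseries (a).} Let $V\subset\bP^k_{\bC}$ be a Zariski closed set, defined by complex forms $h_i$ of the same degree $l$, and set $\theta_V:=\max_i|h_i|/|X|_\infty^l$. The set $U_V:=\red^{-1}(V)=\{\theta_V<1\}$ is open in $\sP^k$. For irreducible $V$, the set of points that reduce to the generic point of $V$ is $U_V\setminus\bigcup_{V'\subsetneq V}U_{V'}$. Let $m(V)$ be its $\nu_f$-measure.

For a Radon measure, any union of open sets agrees with a countable subunion up to a null set. By induction on $\dim V$, it follows that $\nu_f(U_V)=\sum_{V'\subset V}m(V')$, where $V'$ runs over the irreducible subvarieties. So the family $\mathcal V:=\{V:m(V)>0\}$ is countable, and $\sum_{V\in\mathcal V}m(V)=1$. A point that reduces to the generic point of $V$ has rank $\ge\dim V$. By Theorem \ref{th:rank}, $\dim V\le r(f)$ for every $V\in\mathcal V$.

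\medskip
{\bfseries (b).} We check that $\bP^k_{\bC}\notin\mathcal V$. Only $\cS_G$ reduces to the generic point of $\bP^k_{\bC}$. If it is an atom, then $\nu_f=\delta_{\cS_G}$ by mixing. Lemma \ref{th:basic}(3), applied to the coordinates $X_j$, then shows that $G-\log|\cdot|_\infty$ attains its minimum at $\cS_G$. It also attains its maximum there, because $|h|/|X|_\infty^{\deg h}$ is maximal at $\cS_G$ for every form $h$, in particular for the components of $F^n$. So this function is constant, and hence so is $|F(X)|_\infty/|X|_\infty^d$. This means that $f$ has good reduction, contrary to the assumption.

\medskip
{\bfseries (c).} Let $\mu_0=\lim_j\mu_{f_{t_j}}$ be a weak limit point, where $t_j\to0$. The function $\theta_V$ is continuous on the hybrid space. For $\epsilon>0$, the open set $\{\theta_V<e^{-\epsilon}\}$ meets the fiber over $t$ in the Euclidean neighborhood $\{\theta_V<|t|^\epsilon\}$ of $V$. By Fact \ref{th:hybrid}, every closed Euclidean neighborhood $N$ of $V$ satisfies
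\begin{gather*}
\mu_0(N)\ge\limsup_j\mu_{f_{t_j}}(N)\ge\nu_f(\{\theta_V<e^{-\epsilon}\}).
\end{gather*}
Shrinking $N$ and letting $\epsilon\to0$, we get $\mu_0(V)\ge\nu_f(U_V)$. Applied to the finite unions of members of $\mathcal V$, this shows that $\mu_0$ is carried by $\bigcup_{V\in\mathcal V}V$.

If $k=1$ or $r(f)=0$, then $\mathcal V$ consists of closed points. The inequalities $\mu_0(\{x\})\ge m(\{x\})$ then force $\mu_0=\sum_xm(\{x\})\delta_x=\red_*\nu_f$. The limit point is thus unique, and $\mu_{f_t}$ converges to it.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{th:multiplier}}]
The two formulations of (a) are equivalent by Theorem \ref{th:rigid}. The scheme of fixed points of the $n$-th iterate is finite and flat over the space of endomorphisms of degree $d$, and its degree is $\sum_{i\le k}d^{in}$. So the monic polynomial
\begin{gather*}
P_n(t,\lambda):=\prod_{f_t^n(p)=p}\det\bigl(\lambda-Df_t^n(p)\bigr),
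\end{gather*}
in which the points $p$ are counted with multiplicity, has coefficients in $\cO(\bD)[t^{-1}]$. Its roots in $\bL$ are the multipliers of $f^n$ at its classical fixed points.

Assume (a). By Theorem \ref{th:rigid}(iv), the powers of each such multiplier are bounded, so it has absolute value $\le1$. The coefficients of $P_n$ are therefore holomorphic at $t=0$, which gives (c).

Assume (c). Then the coefficients of $P_n$ are holomorphic on $\bD$, and $\rho_n$ extends subharmonically to $\bD$. By the maximum principle, for $|t|\le1/2$,
\begin{gather*}
\rho_n(t)\le\max_{|s|=1/2}\rho_n(s)\le C^n,
\end{gather*}
where $C$ bounds the Fubini--Study norm of $Df_s$ for $|s|=1/2$. This is (d).

Assume (d), with $C\ge1$. Fact \ref{th:BDM} gives $0\le L(f_t)\le k\log C$ for $0<|t|\le1/2$, which is (b). Finally, (b) implies (a) by Fact \ref{th:hybrid}.
\end{proof}

\section{Examples}\label{sec:example}

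For $0\le r\le k$, consider the meromorphic family of quadratic endomorphisms
\begin{gather*}
f(z)=\bigl(z_1^2,\ldots,z_r^2,\ (z_{r+1}^2-1)/t,\ldots,(z_k^2-1)/t\bigr).
\end{gather*}
The closed set $\{|z_1|=\cdots=|z_k|=1\}$ of $\sP^k(\bL)$ is backward invariant and contains $\cS_G$, so it contains $\sJ(f)$. On this set $Df$ is diagonal, with $r$ entries of absolute value $1$ and $k-r$ entries of absolute value $e$. Hence $r(f)=r$. As $t\to0$, $\mu_{f_t}$ tends to the product of the Haar measure on the unit torus of $\bC^r$ and the uniform measure on $\{\pm1\}^{k-r}$. This limit charges no subvariety of dimension $<r$. Taking $r<k$, we see that the bound in Theorem \ref{th:limit} is sharp.

Next, let $\varphi_t$ be the Latt\`es map of degree $4$ induced by duplication on the curve $y^2=x(x-1)(x-t)$, and let $f_t$ be its $k$-th symmetric product, acting on $\operatorname{Sym}^k\bP^1=\bP^k$. These are Latt\`es maps with $L(f_t)=k\log2$, so $f$ satisfies the conditions of Theorem \ref{th:rigid}. The diagonal is an invariant rational curve on which $f$ acts as $\varphi$, and $\nu_\varphi$ is the uniform measure on a segment \cite[\S5.1]{FRL10}. So the restriction of $G$ to this curve does not define a model metric, and $f$ has good reduction in no system of coordinates. By step {\bfseries (d)} in Section \ref{sec:proofB}, all the endomorphisms of degree $4$ near $f$ have the same Green function. Thus, for every $k$, there is a non-empty open set of maps with $L=0$ that do not have potential good reduction.

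Finally, the assumption on the residue characteristic cannot be dropped. Over $\bC_p$, the map $z\mapsto z^p$ has Lyapunov exponent $\log|p|<0$. The phenomena that occur in positive residue characteristic when $k=1$ are described in \cite{FRL25}.

\end{document}
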